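\documentclass[a4paper,10pt,leqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemm}[theo]{Lemma}
\newtheorem{coro}[theo]{Corollary}
\newtheorem*{thma}{Theorem A}
\newtheorem*{thmb}{Theorem B}
\newtheorem*{thmc}{Theorem C}

\newcommand{\R}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\om}{\omega}
\newcommand{\ddc}{dd^c}
\newcommand{\Ric}{\mathrm{Ric}\,}
\newcommand{\tr}{\mathrm{tr}}
\newcommand{\Aut}{\mathrm{Aut}}
\newcommand{\reg}{\mathrm{reg}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\fk}{\mathfrak{k}}
\newcommand{\fn}{\mathfrak{n}}
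\newcommand{\fq}{\mathfrak{q}}
\newcommand{\fv}{\mathfrak{v}}
\newcommand{\wt}{\widetilde}

\begin{document}

\title[A decomposition theorem for stable varieties]{A decomposition theorem for varieties of general type and normal stable varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle
\tableofcontents

\section*{Introduction}

Up to a finite étale cover, a compact Kähler-Einstein manifold is a product of pieces of a few basic types. In zero curvature this is the Beauville-Bogomolov decomposition \cite{Bea83}. In negative curvature, that is when $K_X$ is ample, it follows from the theorems of de Rham and Berger and from the work of Nadel \cite{Nad} and Frankel \cite{Fra}. The pieces are then a compact quotient of a bounded symmetric domain and manifolds with full unitary holonomy.

The Minimal Model Program produces singular varieties, and it is natural to ask for the same statements in that setting. For varieties with log terminal (klt) singularities, the case of zero curvature was settled in \cite{Dru, GGK, HP, BGL} and the case of positive curvature in \cite{DGP}. The remaining case contains the canonical models of all varieties of general type. There, to our knowledge, only the infinitesimal statement was available, namely the polystability of the tangent sheaf \cite{Gue}. The purpose of this paper is to settle the case of negative curvature, and to do so for \emph{log canonical} (lc) singularities.

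By a \emph{normal stable variety} we mean a normal complex projective variety $X$ with lc singularities and ample canonical divisor. Berman and Guenancia \cite{BG} proved that $X_\reg$ then carries a unique Kähler metric $\om$ such that
\[
\Ric\om=-\om,\qquad \int_{X_\reg}\om^n=K_X^n,\qquad n=\dim X .
\]
We call it the Kähler-Einstein metric of $X$. Recall that a finite surjective morphism of normal varieties is \emph{quasi-étale} if it is étale in codimension one.

\begin{thma}
Let $X$ be a normal stable variety. There is a quasi-étale cover
\[
S\times Y_1\times\cdots\times Y_\ell\longrightarrow X
\]
by a product of normal stable varieties, under which the Kähler-Einstein metric pulls back to the product of the Kähler-Einstein metrics, and such that:
\begin{enumerate}
\item The metric of $S$ is locally isometric to a bounded symmetric domain $D$. If $X$ is klt, one can take for $S$ a smooth compact quotient $D/\Gamma$.
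\item The metric of $Y_j$ has holonomy $\mathrm U(\dim Y_j)$ and has no non-zero local Killing field. The tangent sheaf of $Y_j$ and all its non-zero reflexive Schur powers are slope stable for the canonical polarization, and they remain so on every quasi-étale cover.
\end{enumerate}
\end{thma}

Here $S$ may be a point and $\ell$ may be zero. In general $S$ does not split further, as Hilbert modular varieties show. It is worth noting that the Beauville-Bogomolov decomposition is false for lc singularities \cite{BFPT}, so the situation is better in negative curvature than in zero curvature.

The first half of the proof is a description of all local symmetries of $\om$. Let $\fg$ be the Lie algebra of Killing fields on the universal cover of $X_\reg$. These fields are not assumed to be complete. The group $\pi_1(X_\reg)$ acts on $\fg$.

\begin{thmb}
Let $X$ be a normal stable variety and let $\fh\subset\fg$ be a non-zero subalgebra invariant under $\pi_1(X_\reg)$. Then $(X_\reg,\om)$ is locally a Riemannian product $D'\times N$, where $D'$ is an open subset of a bounded symmetric domain and $\fh$ is the algebra of all Killing fields of $D'$.
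\end{thmb}

As a consequence we obtain a singular version of the theorem of Nadel and Frankel on automorphisms of covering spaces.

\begin{thmc}
Let $X$ be a normal stable variety and let $\widehat U\to X_\reg$ be a connected Galois covering, finite or not. Then $\Aut(\widehat U)$ preserves the Kähler-Einstein metric and is a Lie group. Its Lie algebra is that of $\Aut(D')$, where $D'$ is a product of irreducible factors of the domain $D$ in Theorem A. In particular $\Aut(\widehat U)$ is discrete if $S$ is a point.
\end{thmc}

The obstacle to the classical proofs is that $\om$ is in general incomplete. The global de Rham theorem is then unavailable, and Killing fields need not generate a group action. We get around this with the guiding idea of \cite{BG}, which is that the volume identity $\int\om^n=K_X^n$ can be used in place of completeness. It enters at four points.
\begin{enumerate}
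\item It gives a Stokes formula for functions with logarithmic poles along the singular set, and hence a Bochner principle.
\item It bounds the area of the leaves of the relevant foliations, which makes them algebraic.
\item It forces the Lelong numbers of $\om$ to vanish. This prevents general leaves from meeting at singular points, and it turns a birational product structure into a finite one.
\item It shows that $\om^n$ is the largest volume form of its kind on any Galois covering.
\end{enumerate}

\subsection*{Further comparison with previous results}

\subsubsection*{Canonically polarized manifolds}
For smooth $X$, the splitting of the universal cover was studied by Yau \cite{Yau93} and Beauville \cite{Bea00}. Nadel \cite{Nad} proved that the identity component of its automorphism group is semisimple, and Frankel \cite{Fra} split off the symmetric factor by means of harmonic maps. Claudon and Touzet \cite{CT} extended this to regular transversely Kähler foliations on compact Kähler manifolds.

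Our first step in the proof of Theorem B, which rules out abelian ideals by semistability, is Nadel's idea, applied here to local systems. The last step is a special case of Borel's analysis of homogeneous Kähler manifolds \cite{Bor}. In between we use no harmonic maps. We show instead that the complex isotropy algebras are parabolic, and the resulting map to a flag manifold splits the tangent bundle.

\subsubsection*{Singular varieties}
The Bochner principle of \S\ref{sec:prelim} is in substance due to Guenancia \cite{Gue}; see also \cite{GGK}. We include a short proof of the form that we need. Uniformization theorems for klt varieties, such as \cite{GKPT}, treat situations where $S$ is the only factor, and our proof that $S$ can be taken smooth in the klt case follows that work.

The general plan of passing from holonomy to algebraic foliations and then to a product comes from \cite{Dru, GGK, HP, DGP}. The algebraicity criteria used there rest on positivity properties of the foliation. They do not apply here, since every summand of $T_X$ has negative slope. The splitting results for algebraic foliations in \cite{Dru, DGP} also require klt singularities. Propositions \ref{prop:alg} and \ref{prop:split} replace these two ingredients.

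\subsection*{Organization of the paper}
\begin{itemize}
\item \S\ref{sec:prelim}: We recall what we need from \cite{BG} and derive the Stokes formula and the Bochner principle.
\item \S\ref{sec:sym}: We prove Theorem B.
\item \S\ref{sec:alg}: We show that the foliation orthogonal to a factor without Killing fields has algebraic leaves.
\item \S\ref{sec:split}: We show that a parallel algebraic foliation comes from a product, and we prove Theorem A.
\item \S\ref{sec:app}: We give applications, including Theorem C.
\item \S\ref{sec:outlook}: We point out two questions that are not answered here.
\end{itemize}

\section{Preliminaries}
\label{sec:prelim}

Throughout, $X$ is a normal stable variety of dimension $n$ and $U=X_\reg$. We set $\ddc=\frac{i}{2\pi}\partial\bar\partial$ and $\Ric\om=-\ddc\log\om^n$, and we normalize curvature forms accordingly. We write $\Delta=\tr_\om\ddc$.

\subsection*{The Kähler-Einstein metric}

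Fix a log resolution $\pi:\wt X\to X$ which is an isomorphism over $U$ and carries a $\pi$-ample exceptional divisor. Let $E=\wt X\setminus U$ and let $s$ be the canonical section of $\cO(E)$, with a smooth norm $|s|\le 1$. Let $\om_0$ be a Kähler form on $\wt X$.

\begin{theo}[\cite{BG}]
\label{thm:bg}
There is a unique Kähler metric $\om$ on $U$ with $\Ric\om=-\om$ and $\int_U\om^n=K_X^n$. The weight $\phi=\log\om^n$ extends to a psh weight on $K_X$. It is the only psh weight with full Monge-Ampère mass that solves $\langle(\ddc\phi)^n\rangle=e^{\phi}$. Moreover there are $C,N>0$ such that
\begin{equation}
\label{eq:poly}
C^{-1}|s|^{N}\om_0\le\om\le C|s|^{-N}\om_0\quad\text{on }U.
\end{equation}
\end{theo}

The bounds \eqref{eq:poly} are a weak form of the Laplacian estimates in \cite[\S4]{BG}. Finite étale covers of $U$ extend to quasi-étale covers of $X$. Quasi-étale covers and products of normal stable varieties are again normal stable varieties. By uniqueness, the Kähler-Einstein metric is compatible with both operations. We will also use that $\Aut(X)$ is finite \cite{BHPS}, \cite[\S5]{BG}.

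\begin{lemm}
\label{lem:mass}
Let $\mu:W\to X$ be a generically finite surjective morphism from a projective manifold. Let $W_1\subset\mu^{-1}(U)$ be a dense Zariski open set.
\begin{enumerate}
\item All Lelong numbers of the current $\ddc\mu^*\phi$ vanish.
\item If $\eta_1,\dots,\eta_{n-k}$ are smooth closed real $(1,1)$-forms on $W$, then
\[
\int_{W_1}\mu^*\om^k\wedge\eta_1\wedge\dots\wedge\eta_{n-k}=(\mu^*K_X)^k\cdot\{\eta_1\}\cdots\{\eta_{n-k}\},
\]
and the integral converges absolutely.
\end{enumerate}
\end{lemm}

\begin{proof}
The class $\mu^*K_X$ is semipositive and big, and $\ddc\mu^*\phi$ has full mass in it. By \cite[Theorem 1.1]{DDL}, a current of full mass in a nef and big class has zero Lelong numbers, and it still has full mass after a Kähler form is added. This gives (1). It also gives
\[
\int_{W_1}(\mu^*\om+t\eta)^n=(\mu^*K_X+t\{\eta\})^n
\]
for every Kähler form $\eta$ and every $t>0$. Comparing coefficients in $t$ proves (2) when all the $\eta_i$ equal $\eta$. The general case follows by polarization, since every closed real $(1,1)$-form is a difference of Kähler forms.
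\end{proof}

\subsection*{A Stokes formula}

\begin{lemm}
\label{lem:stokes}
Let $w:U\to[-\infty,+\infty)$ be continuous, and finite and smooth outside a proper analytic subset $A$. Assume that $w=-\infty$ on $A$ and that $w\le -N\log|s|^2+C$ for some constants $N,C>0$. If the negative part of $\Delta w$ is integrable for $\om^n$, then
\[
\int_{U\setminus A}\Delta w\;\om^n\le0 .
\]
\end{lemm}

\begin{proof}
Let $\eta_E$ be the curvature form of $\cO(E)$ and put $v=w+(N+1)\log|s|^2$. Then $v\to-\infty$ at $E$, and $\Delta v=\Delta w-(N+1)\tr_\om\eta_E$. By Lemma \ref{lem:mass}, the function $\tr_\om\eta_E$ is integrable. Its integral is $n\,E\cdot(\pi^*K_X)^{n-1}$, which is zero because $E$ is exceptional.

Choose a smooth convex function $\chi$ with $\chi'=0$ on $(-\infty,-1]$ and $\chi'=1$ on $[0,+\infty)$. The function $\chi(v+j)$ is smooth on $U$ and constant outside a compact set. Hence
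\[
0=\int_U\Delta\chi(v+j)\,\om^n\ge\int_{U\setminus A}\chi'(v+j)\,\Delta v\;\om^n .
\]
Let $j\to+\infty$, using monotone convergence for the positive part of $\Delta v$ and dominated convergence for its negative part.
\end{proof}

\subsection*{The Bochner principle}

For a line bundle $\cL$ on $U$ we put $\deg\cL=m^{1-n}\deg\cL|_C$. Here $C\subset U$ is a general complete intersection curve of the very ample system $|mK_X|$.

\begin{prop}
\label{prop:bochner}
Let $\cL\subset T_U^{\otimes a}\otimes\Omega_U^{\otimes b}$ be a saturated coherent analytic subsheaf of rank one. Then
\[
\deg\cL\le\frac{b-a}{n}\,K_X^n .
\]
If equality holds, then $\cL$ is a parallel subbundle.
\end{prop}

\begin{proof}
Express a local generator of $\cL$ in a rational frame. The ratios of its coordinates are meromorphic functions on $U$. Since $X$ is normal and $X\setminus U$ has codimension at least two, they are rational by Levi's extension theorem. So $\cL$ extends to an invertible subsheaf $\wt\cL$ of $T_{\wt X}^{\otimes a}\otimes\Omega_{\wt X}^{\otimes b}$.

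Give $\wt\cL$ a smooth metric with curvature $\eta$. View the inclusion as a section $\sigma$ of $\wt\cL^{-1}\otimes T^{\otimes a}\otimes\Omega^{\otimes b}$, and measure it with this metric and with $\om$. By \eqref{eq:poly}, the function $w=\log|\sigma|^2$ has the growth required in Lemma \ref{lem:stokes}. As $\Ric\om=-\om$, the Bochner formula reads
\[
\Delta w=Q+(a-b)+\tr_\om\eta .
\]
The term $Q\ge0$ is a fixed multiple of $|\sigma|^{-4}\big(|\nabla\sigma|^2|\sigma|^2-|\langle\nabla\sigma,\sigma\rangle|^2\big)$. Lemmas \ref{lem:mass} and \ref{lem:stokes} give
\[
\int_UQ\,\om^n+(a-b)K_X^n+n\deg\cL\le0 .
\]
This is the inequality. In the equality case $Q=0$, so $\cL$ is parallel on $\{\sigma\ne0\}$. It then extends by parallel transport to a parallel subbundle on $U$, which agrees with $\cL$ because both are saturated.
\end{proof}

\begin{coro}
\label{cor:bochner}
\leavevmode
\begin{enumerate}
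\item For $k>0$, every holomorphic map from a flat line bundle on $U$ to $T_U^{\otimes k}$ is zero.
\item Every holomorphic endomorphism $P$ of $T_U$ with $P^2=P$ is parallel.
\end{enumerate}
\end{coro}

\begin{proof}
A flat line bundle has degree zero, and saturation does not decrease the degree. This gives (1). For (2), assume $P\ne0$. The saturation of $\cO_U\cdot P$ has non-negative degree, so it is parallel. Thus $\nabla P=\alpha\otimes P$ for a $1$-form $\alpha$. As $\tr P$ is a non-zero constant, $\alpha=0$.
\end{proof}

\subsection*{Holonomy and Killing fields}

The following facts do not require completeness; see \cite[Chapter 10]{Bes}. Let $\wt U$ be the universal cover of $U$. The metric $\om$ is real analytic, and it has no flat local factor because its Ricci form is non-degenerate. Hence $T_{\wt U}$ is an orthogonal sum of irreducible parallel subbundles. These are unique up to order, so $\pi_1(U)$ permutes them, and every parallel subbundle is a sum of some of them. Locally, $\om$ is the product of Kähler-Einstein metrics tangent to these subbundles. By Berger's theorem, an irreducible factor of dimension $q$ which is not locally symmetric has holonomy $\mathrm U(q)$.

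By Nomizu's theorem \cite{Nom}, every germ of a Killing field extends to $\wt U$. Thus $\fg$ is also the algebra of germs of Killing fields at any given point.

Killing fields are automatically holomorphic. Indeed, the Ricci form shows that the complex structure $J$ lies in the holonomy algebra, so $J$ commutes with every parallel endomorphism. For $\xi\in\fg$, the endomorphism $L_\xi J$ is parallel and anticommutes with $J$, so it vanishes.

Finally, the Einstein equation shows that a fixed multiple $u_\xi$ of $\mathrm{div}(J\xi)$ satisfies $du_\xi=\iota_\xi\om$. This Hamiltonian is natural under holomorphic isometries. Therefore
\begin{equation}
\label{eq:ham}
\om(\xi,\xi')=\xi'\cdot u_\xi=u_{[\xi',\xi]},\qquad \xi,\xi'\in\fg .
\end{equation}

\section{Local symmetries of the Kähler-Einstein metric}
\label{sec:sym}

Let $\fh$ be as in Theorem B and put $\fh_\CC=\fh\otimes_\R\CC$. Evaluating the $(1,0)$-parts of vector fields gives a $\pi_1(U)$-equivariant holomorphic map
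\[
e:\fh_\CC\otimes\cO_{\wt U}\longrightarrow T_{\wt U}.
\]
For $x\in\wt U$, the kernel $\fq_x$ of $e_x$ is a complex subalgebra of $\fh_\CC$.

\begin{proof}[Proof of Theorem B]
The proof has four steps.

\medskip
\noindent\textbf{Step 1.} \emph{The algebra $\fh$ is semisimple.}

Suppose not, and let $\fa$ be the last non-zero term in the derived series of the radical of $\fh$. It is abelian and $\pi_1(U)$-invariant. Put $k=\dim\fa$. Choose a point $x$ where the space $\fa(x)=\{\xi(x):\xi\in\fa\}$ has maximal dimension.

We claim that $\dim\fa(x)=k$. Let $\xi\in\fa$ vanish at $x$, and consider the skew-symmetric endomorphism $A=\nabla\xi(x)$. Since $\fa$ is abelian, $A$ kills $\fa(x)$. The evaluation map has constant rank near $x$, so there is a smooth family $\xi_y\in\fa$ with $\xi_x=\xi$ and $\xi_y(y)=0$. Differentiating this identity at $y=x$ shows that the image of $A$ lies in $\fa(x)$. So $A^2=0$, hence $A=0$. A Killing field which vanishes to first order at a point is zero, and the claim follows.

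By \eqref{eq:ham} the space $\fa(x)$ is isotropic, so it is orthogonal to $J\fa(x)$. Hence $e_x$ is injective on $\fa_\CC$. Then $\Lambda^ke$ defines a non-zero map from the flat line bundle associated with $\Lambda^k\fa_\CC$ to $\Lambda^kT_U$. This contradicts Corollary \ref{cor:bochner}(1).

\medskip
\noindent\textbf{Step 2.} \emph{Each $\fq_x$ is a parabolic subalgebra.}

Identify $\fh_\CC$ with its dual by the Killing form. The transpose $e_x^t:\Omega_{\wt U,x}\to\fh_\CC$ then has image $\fn_x:=\fq_x^\perp$. For $k\ge1$, the polynomial $y\mapsto\tr\big((\mathrm{ad}\,y)^k\big)$ is invariant under all automorphisms of $\fh_\CC$. Its composition with $e^t$ therefore descends to a holomorphic section of $\mathrm{Sym}^kT_U$. By Corollary \ref{cor:bochner}(1) this section vanishes. So all elements of $\fn_x$ are nilpotent.

The case $k=2$ shows that $\fn_x$ is isotropic, that is, $\fn_x\subset\fq_x$. Invariance of the Killing form gives $[\fq_x,\fn_x]\subset\fn_x$. Thus $\fn_x$ is a subalgebra consisting of nilpotent elements, and it lies in the nilradical of some Borel subalgebra. Taking orthogonals, $\fq_x$ contains that Borel subalgebra.

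\medskip
\noindent\textbf{Step 3.} \emph{The image of $e$ generates a parallel subbundle.}

The sheaf $\mathcal K=\ker e$ is saturated. It is therefore a subbundle on an invariant open set $\wt U_1$ whose complement is analytic of codimension at least two. At a general point $x$ its fibre is $\fq_x$. The parabolic subalgebras of a given dimension form a finite disjoint union of flag manifolds, which is closed in the Grassmannian. So $\mathcal K$ defines a holomorphic map
\[
\Phi:\wt U_1\longrightarrow\mathrm{Fl}
\]
to one flag manifold of $\fh_\CC$.

A parabolic subalgebra is its own normalizer, so $T_\fq\mathrm{Fl}=\fh_\CC/\fq$. On $\wt U_1$ we thus have two maps
\[
\bar e:(\fh_\CC\otimes\cO)/\mathcal K\longrightarrow T_{\wt U_1},\qquad
d\Phi:T_{\wt U_1}\longrightarrow(\fh_\CC\otimes\cO)/\mathcal K .
\]
The local flow of $\xi\in\fh$ preserves $\fh$ and moves the algebras $\fq_x$ by the adjoint action of $\xi$. With the appropriate sign in the identification of $T_\fq\mathrm{Fl}$, this says that $d\Phi\circ\bar e=\mathrm{id}$.

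It follows that $P=\bar e\circ d\Phi$ is a holomorphic idempotent. It is $\pi_1(U)$-invariant, and by Hartogs' theorem it defines an endomorphism of $T_U$. By Corollary \ref{cor:bochner}(2) its image $\F$ is parallel. All elements of $\fh$ are sections of $\F$, and $d\Phi$ is an isomorphism on $\F$.

Write the metric locally as a product $D'\times N$ with $T_{D'}=\F$. Let $\xi\in\fh$, $v\in\F^\perp$ and $v'\in\F$. Then $\nabla_v\xi$ lies in $\F$, and
\[
\langle\nabla_v\xi,v'\rangle=-\langle\nabla_{v'}\xi,v\rangle=0 .
\]
So $\nabla_v\xi=0$, and $\fh$ is an algebra of Killing fields of $D'$. The map $\Phi$ restricts to an $\fh$-equivariant local biholomorphism from $D'$ to $\mathrm{Fl}$.

\medskip
\noindent\textbf{Step 4.} \emph{The factor $D'$ is symmetric.}

Let $H$ be the connected adjoint group of $\fh$. It has finitely many orbits in $\mathrm{Fl}$ \cite{Wol}. We may therefore choose $x$ so that $\fq=\fq_x=\Phi(x)$ lies in an open orbit. Let $V$ be the identity component of the stabilizer of $\fq$. Its Lie algebra $\fv=\fh\cap\fq$ consists of the fields in $\fh$ that vanish at $x$. Hence $V$ preserves the Euclidean norm $|\xi(x)|^2+|\nabla\xi(x)|^2$ on $\fh$, and $V$ is compact.

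The space $H/V$ covers the open orbit, so it is a complex manifold. The metric of $D'$ at $x$ extends to an $H$-invariant metric on $H/V$. By equivariance, $\Phi$ identifies this metric with that of $D'$ near $x$. In particular $H/V$ is Kähler-Einstein with negative curvature.

Let $K\supset V$ be a maximal compact subgroup of $H$. The algebra $\fv_\CC=\fq\cap\bar\fq$ is an intersection of two parabolic subalgebras, so it contains a Cartan subalgebra of $\fh_\CC$. A maximal torus of $V$ is thus a Cartan subgroup of both $K$ and $H$. The root space decomposition for this torus shows that $\fq\cap\fk_\CC$ is parabolic in $\fk_\CC$. Therefore $K/V$ is a compact complex submanifold of $H/V$.

A wedge product of vector fields from $\fh_\CC$ gives a holomorphic section $\tau$ of the anticanonical bundle of $H/V$ which does not vanish at the base point. Since the Ricci curvature is negative, $\log|\tau|^2$ is strictly psh away from the zeros of $\tau$. By the maximum principle $K/V$ is a point.

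So $H/V=H/K$ is a Hermitian symmetric space of non-compact type. As $\fh$ acts faithfully, it is the full algebra of Killing fields of this space. By analyticity and Nomizu's theorem, the same description holds near every point of $U$.
\end{proof}

\begin{coro}
\label{cor:local}
An irreducible local factor of $\om$ is either locally symmetric, or it has full unitary holonomy and no non-zero local Killing field.
\end{coro}

\begin{proof}
A local Killing field of a factor defines an element of $\fg$ tangent to that factor. If $\fg\ne0$, Theorem B with $\fh=\fg$ shows that all elements of $\fg$ are tangent to the locally symmetric factors. The statement on holonomy is Berger's theorem.
\end{proof}

\section{Algebraicity of the leaves}
\label{sec:alg}

In this section and the next one we consider a parallel orthogonal decomposition
\[
T_U=\F\oplus\G,\qquad \mathrm{rk}\,\F=q>0,\qquad\mathrm{rk}\,\G=p>0 .
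\]
Both summands are foliations, and they are algebraic subsheaves by Levi's theorem. Accordingly $\om=\om_\F+\om_\G$, where the two forms are closed and semipositive. In a local product chart each of them is pulled back from the corresponding factor.

\begin{prop}
\label{prop:alg}
Assume that the local factor tangent to $\F$ has no non-zero local Killing field. Then $\G$ is algebraically integrable.
\end{prop}

\begin{proof}
The scalar Weyl invariants of a Riemannian manifold are the complete contractions of products of covariant derivatives of its curvature tensor. By \cite{CO}, on a dense open set their common level sets are locally the orbits of the local Killing fields.

The Weyl invariants of the factor tangent to $\F$ are globally defined real analytic functions on $U$. They are constant on the leaves of $\G$. Since the factor has no Killing field, we can choose $2q$ of them such that the map
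\[
I:U\longrightarrow\R^{2q}
\]
is a submersion at some point. Let $dc$ be the standard volume form of $\R^{2q}$ and write $I^*dc=\lambda\,\om_\F^q$. The function $\lambda$ is real analytic, constant on the leaves of $\G$, and not identically zero.

If $c$ is a regular value of $I$, then $I^{-1}(c)$ is a closed submanifold of $U$. Its connected components are leaves of $\G$. By Sard's theorem this holds for almost every $c$.

Next we bound the area of these leaves. Let $\om_{FS}$ be a Fubini-Study form for a projective embedding of $X$, and set $U_m=\{0<|\lambda|<m\}$. This open set is a union of leaves. Fubini's theorem and Lemma \ref{lem:mass} give
\[
\int_{\R^{2q}}\Big(\int_{I^{-1}(c)\cap U_m}\om_{FS}^p\Big)dc
=\int_{U_m}|\lambda|\,\om_{FS}^p\wedge\om_\F^q
\le m\int_U\om_{FS}^p\wedge\om^q<+\infty .
\]
The sets $U_m$ cover $U$ up to a null set. So almost every point of $U$ lies on a leaf which is closed in $U$ and has finite Fubini-Study volume. By Bishop's extension theorem \cite{Bis}, the closure of such a leaf in $X$ is analytic, hence algebraic.

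The $p$-dimensional subvarieties tangent to $\G$ form countably many algebraic families. Their union has positive measure, so one of these families dominates $X$. This means that the general leaf of $\G$ is algebraic.
\end{proof}

\section{The product decomposition}
\label{sec:split}

\subsection{From algebraic leaves to products}

\begin{prop}
\label{prop:split}
Assume that $\G$ is algebraically integrable. Then there are normal stable varieties $Y,Z$ and a quasi-étale cover $\psi:Y\times Z\to X$ under which $\F$ and $\G$ pull back to $T_Y$ and $T_Z$.
\end{prop}

\begin{proof}
Choose projective manifolds $W$ and $B$, a birational morphism $\mu:W\to X$, and a fibration $f:W\to B$ whose general fibres are the closures of the leaves of $\G$. Let $W_1\subset W$ be a dense Zariski open set which $\mu$ embeds in $U$.

After shrinking $W_1$, there is a dense Zariski open set $B^\circ\subset B$ such that $f:W_1\to B^\circ$ is a surjective submersion with connected fibres tangent to $\G$. The form $\om_\F$ is closed with kernel $\G$. Hence $\om_\F=f^*\beta$ on $W_1$ for a Kähler form $\beta$ on $B^\circ$.

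\medskip
\noindent\textbf{Step 1.} \emph{General leaves have disjoint closures.}

The forms $\om_\F$ and $\om_\G$ are dominated by $\om$, so they have finite mass. By the Skoda-El Mir theorem, their extensions by zero are closed positive currents $\Theta_\F$ and $\Theta_\G$ on $W$. By Lemma \ref{lem:mass}(1), the current $\ddc\mu^*\phi$ charges no divisor, so
\[
\Theta_\F+\Theta_\G=\ddc\mu^*\phi .
\]
In particular both currents have zero Lelong numbers. Their classes are therefore nef \cite{Dem}, and their sum is $\mu^*K_X$. It follows that $\{\Theta_\F\}\cdot C=0$ for every irreducible curve $C$ contracted by $\mu$.

On $W^\circ=f^{-1}(B^\circ)$ the current $\Theta_\F$ is the smooth form $f^*\beta$. Suppose that such a curve $C$ meets $W^\circ$. Then $\Theta_\F$ restricts to a positive measure on the normalization of $C$, and this measure has total mass zero. So $f^*\beta$ vanishes on $C\cap W^\circ$, and $f(C)$ is a point.

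The fibres of $\mu$ are connected and projective. Hence a fibre which meets $W^\circ$ is contained in a single fibre of $f$. As $X$ is normal, $f$ descends to a proper morphism
\[
g:X^\circ\longrightarrow B^\circ
\]
on the Zariski open set $X^\circ=\mu(W^\circ)$.

\medskip
\noindent\textbf{Step 2.} \emph{The family $g$ is trivial after a finite base change.}

By continuity, $g^*\beta=\om_\F$ on all of $U\cap X^\circ$. So there $dg$ has kernel $\G$ and maps $\F$ isomorphically to $g^*T_{B^\circ}$.

Let $B_1\subset B^\circ$ be a small coordinate polydisc. The coordinate vector fields lift to holomorphic sections of $\F$ on $U\cap g^{-1}(B_1)$. These lifts commute because $\F$ is integrable. By normality they extend to vector fields on the complex space $g^{-1}(B_1)$, and so they have local flows \cite{Kau}. Since $g$ is proper, these flows give an isomorphism
\[
g^{-1}(B_1)\simeq Z\times B_1,
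\]
where $Z$ is a fibre of $g$. Under this isomorphism $\F$ is the horizontal foliation and $\om=\om|_Z\oplus\beta$.

The variety $Z$ is normal and lc, and $K_Z=K_X|_Z$ is ample. Thus $Z$ is a normal stable variety and $\Aut(Z)$ is finite. The scheme $\mathrm{Isom}_{B^\circ}(Z\times B^\circ,X^\circ)$ is of finite type, since isomorphisms preserve the canonical polarization. By local triviality it is a finite étale cover of $B^\circ$. Let $B'$ be one of its connected components. Then $B'\to B^\circ$ is Galois with group $\Lambda\subset\Aut(Z)$, and we get an algebraic isomorphism
\[
X^\circ\simeq(Z\times B')/\Lambda .
\]
Two local trivializations of $g$ differ by a constant element of $\Aut(Z)$. Hence the pull-back of $\F$ to $Z\times B'$ is horizontal, and the pull-back of $\om$ is $\om|_Z\oplus\beta$.

In particular $\F$ is algebraically integrable too. We may thus apply all of the above with $\F$ and $\G$ exchanged. This shows that the closure $Y$ of a general leaf of $\F$ is a normal stable variety. For general $z\in Z$ the map $\{z\}\times B'\to X^\circ$ is injective, and its image is dense in such a closure. So $B'$ is birational to $Y$. We obtain a generically finite rational map
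\[
\psi:Y\times Z\dashrightarrow X
\]
with $\psi^*\om=\om|_Y\oplus\om|_Z$ on a dense Zariski open set.

\medskip
\noindent\textbf{Step 3.} \emph{The forms $\om|_Y$ and $\om|_Z$ are the Kähler-Einstein metrics of $Y$ and $Z$.}

By the local product structure, $\om|_Z$ is a Kähler metric on $Z_\reg=Z\cap U$ with Ricci form $-\om|_Z$. Moreover all fibres of $g$ are isometric. Let $\eta$ be a Kähler form on $B$. By Fubini's theorem and Lemma \ref{lem:mass}(2),
\[
\int_{Z_\reg}\om^p\cdot\int_B\eta^q=\int_{W_1}\om^p\wedge f^*\eta^q
=(\mu^*K_X)^p\cdot\{f^*\eta\}^q=K_Z^p\int_B\eta^q .
\]
So $\om|_Z$ has volume $K_Z^p$, and Theorem \ref{thm:bg} identifies it. The same argument applies to $Y$.

\medskip
\noindent\textbf{Step 4.} \emph{The map $\psi$ is a quasi-étale morphism.}

Resolve $\psi$ by a projective manifold $W'$, with morphisms $a:W'\to Y\times Z$ and $b:W'\to X$, where $a$ is birational. On a dense Zariski open set, both $a^*K_{Y\times Z}$ and $b^*K_X$ are naturally identified with $K_{W'}$. This identification defines a $\mathbb Q$-divisor
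\[
R=a^*K_{Y\times Z}-b^*K_X
\]
on $W'$. By Step 3, the Kähler-Einstein weights $a^*\phi_{Y\times Z}$ and $b^*\phi_X$ agree on that open set. By the Poincaré-Lelong formula, their curvature currents therefore differ by the current of integration on $R$. Both currents have zero Lelong numbers, by Lemma \ref{lem:mass}(1). Hence $R=0$.

Since $K_{Y\times Z}$ and $K_X$ are ample, a curve in $W'$ is contracted by $a$ if and only if it is contracted by $b$. As $Y\times Z$ is normal, $\psi$ is a finite morphism. Finally $a_*R$ is its ramification divisor, so $\psi$ is quasi-étale.
\end{proof}

\subsection{Proof of Theorem A}

We first construct the product, by induction on $n$. If all local factors of $\om$ are locally symmetric, we take $S=X$. They have negative Ricci curvature, so they are of non-compact type.

Otherwise, choose an irreducible factor $\F\subset T_{\wt U}$ which is not locally symmetric. A subgroup of finite index in $\pi_1(U)$ preserves it. After replacing $X$ by a quasi-étale cover, $\F$ is a parallel subbundle of $T_U$. By Corollary \ref{cor:local}, this factor has full unitary holonomy and no local Killing field.

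If $\F=T_U$ we take $Y_1=X$. If not, Proposition \ref{prop:alg} shows that $\G=\F^\perp$ is algebraically integrable. Proposition \ref{prop:split} then gives a quasi-étale cover $Y_1\times Z\to X$, and we apply the induction hypothesis to $Z$.

We next prove the stability statement in (2). Let $Y$ be a quasi-étale cover of some $Y_j$, and let $q=\dim Y$. Its holonomy is still $\mathrm U(q)$. A Schur power $\mathcal V$ of $T_{Y_\reg}$ is a parallel summand of some $T_{Y_\reg}^{\otimes a}$, and its slope is $-aK_Y^q/q$. Let $\mathcal E\subset\mathcal V$ be a non-zero saturated subsheaf of rank $k$. We apply Proposition \ref{prop:bochner} to $\det\mathcal E\subset T_{Y_\reg}^{\otimes ak}$. It shows that the slope of $\mathcal E$ is at most that of $\mathcal V$, and that $\mathcal E$ is parallel in case of equality. Since $\mathrm U(q)$ acts irreducibly on the fibre of $\mathcal V$, equality forces $\mathcal E=\mathcal V$.

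It remains to treat $S$ when $X$, and hence $S$, is klt. The locally symmetric metric gives a developing map from the universal cover of $S_\reg$ to $D$. This map is a local biholomorphism, equivariant for a representation of $\pi_1(S_\reg)$ in the linear group $\Aut(D)$. By \cite[Theorem 1.5 and \S8.1]{GKP}, after replacing $S$ by a quasi-étale cover, every linear representation of $\pi_1(S_\reg)$ factors through $\pi_1(S)$.

The developing map is then single valued on the regular part of a small neighbourhood of any point of $S$. The differentials of its components trivialize the tangent bundle there. So the reflexive sheaf $T_S$ is locally free. A klt variety with locally free tangent sheaf is smooth \cite[Theorem 6.1]{GKKP}. Thus $S$ is a compact locally symmetric manifold, and $S=D/\Gamma$. \qed

\section{Applications}
\label{sec:app}

\subsection{Varieties of general type}

By \cite{BCHM}, a projective manifold of general type has a canonical model. This model has canonical singularities, and so do its quasi-étale covers. Theorem A therefore gives the following.

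\begin{coro}
The canonical model of a projective manifold of general type has a quasi-étale cover of the form $(D/\Gamma)\times Y_1\times\dots\times Y_\ell$. Here $D/\Gamma$ is a smooth compact quotient of a bounded symmetric domain. Each $Y_j$ is a canonically polarized variety with canonical singularities whose tangent sheaf is stable on every quasi-étale cover.
\end{coro}

\subsection{Split tangent sheaves}

The next statement extends to singular varieties the canonically polarized case of Beauville's results on split tangent bundles \cite{Bea00}.

\begin{coro}
Let $X$ be a normal stable variety and let $T_X=\bigoplus\mathcal E_i$ be any direct sum decomposition.
\begin{enumerate}
\item On the cover of Theorem A, each $\mathcal E_i$ is a sum of some of the $T_{Y_j}$ and of a parallel subsheaf of $T_S$.
\item If every finite dimensional linear representation of $\pi_1(X_\reg)$ has finite image, then $S$ is a point and every $\mathcal E_i$ is an algebraically integrable foliation.
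\end{enumerate}
\end{coro}

\begin{proof}
The projections onto the $\mathcal E_i$ are parallel by Corollary \ref{cor:bochner}(2). So each $\mathcal E_i$ is locally a sum of irreducible factors, which gives (1). Under the assumption of (2), the action of $\pi_1(X_\reg)$ on $\fg$ becomes trivial on a quasi-étale cover. Elements of $\fg$ then define holomorphic vector fields on this cover. They vanish by Corollary \ref{cor:bochner}(1). Hence $\fg=0$ and $S$ is a point, and (1) gives the rest.
\end{proof}

\subsection{Automorphisms of covering spaces}

\begin{proof}[Proof of Theorem C]
We still write $\om$ and $\phi$ for their pull-backs to $\widehat U$. Let $h\in\Aut(\widehat U)$. We first show that $h^*\om=\om$.

Consider the family of weights formed by $\phi$ and by the $\gamma^*h^*\phi$, where $\gamma$ runs over the deck group. Each of them is a smooth psh solution of $(\ddc u)^n=e^u$. By the Ahlfors-Schwarz lemma for volume forms, on any coordinate ball they are all bounded above by the weight of the Poincaré metric of that ball.

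Let $u$ be the upper semicontinuous regularization of their supremum. It is invariant under the deck group, so it is a locally bounded psh weight on $K_U$, and $u\ge\phi$. The inequality $(\ddc u)^n\ge e^u$ is preserved by finite maxima and by bounded increasing limits. It therefore holds for $u$.

Since $X$ is normal, $u$ extends to a psh weight on $K_X$. Its non-pluripolar mass is at most $K_X^n$ \cite{BEGZ}. Hence
\[
K_X^n\ge\int_U(\ddc u)^n\ge\int_Ue^u\ge\int_Ue^\phi=K_X^n .
\]
So $u=\phi$, and in particular $h^*\phi\le\phi$. The same holds for $h^{-1}$. Thus $h^*\phi=\phi$ and $h^*\om=\om$.

It follows that $\Aut(\widehat U)$ is a closed subgroup of the isometry group, and so it is a Lie group. It contains the deck group. Its Lie algebra therefore lifts to a $\pi_1(U)$-invariant subalgebra $\fh\subset\fg$. If $\fh\ne0$, Theorem B identifies it with the Killing algebra of a locally symmetric factor of $\om$. Such a factor is a product of irreducible factors of $D$.
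\end{proof}

\section{Outlook}
\label{sec:outlook}

\subsection{The symmetric factor}
When $S$ is not klt, we have only shown that its metric is locally symmetric. One expects $S$ to be the Baily-Borel compactification of a quotient of $D$ of finite volume. This depends on the completeness of $\om$ towards the non-klt locus, which we have not used or proved. See \cite{FS} for recent work on the metric geometry near that locus.

\subsection{Pairs and non-normal varieties}
The metric of \cite{BG} also exists on lc pairs, and hence on the normalization of any stable variety. It would be interesting to extend Theorem A to this setting. In \S\ref{sec:sym} we needed no growth estimate for Killing fields, because complete intersection curves avoid the singular set. With a boundary divisor this is no longer so, and the local system $\fg$ would have to be controlled along the boundary.

\end{document}
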